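\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}

\newtheorem{alpthm}{Theorem}
\renewcommand{\thealpthm}{\Alph{alpthm}}
\newtheorem{alpcor}[alpthm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bom}{\mathbf{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\boe}{\mathbf{e}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bphi}{\bm{\phi}}
\newcommand{\bpsi}{\bm{\psi}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rd}{\partial}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\nor}[2]{\left\|#1\right\|_{#2}}
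\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title{Stable three-dimensional solitons in bulk chiral magnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the micromagnetic energy of a homogeneous magnet filling $\R^3$ has nonconstant local minimizers of finite energy, for a nonempty open set of material parameters. The energy consists of exchange, the Dzyaloshinskii--Moriya interaction, anisotropy, the Zeeman term, and either the stray field or magnetostriction. Without the Dzyaloshinskii--Moriya interaction, Derrick's theorem excludes such solitons. No confinement, symmetry class, conserved quantity or higher-order term is used. The solitons are finite pieces of a skyrmion string with singular ends. We determine their length to leading order, and show that they form a Lyapunov stable set for every evolution that does not increase the energy. The proof combines a calibration for the end of a string with a surgery whose errors are exponentially small.
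\end{abstract}

\noindent\textbf{Keywords:} skyrmion string, toron, Derrick's theorem, Landau--Lifshitz energy, Dzyaloshinskii--Moriya interaction

\noindent\textbf{Mathematics Subject Classification:} 35C08, 35Q60, 49S05, 82D40

\section{Introduction}

\subsection{Introduction}

Consider a magnet that occupies all of space and is uniformly magnetized in a direction $\boe\in\Sp$ at infinity. Its states are the elements of
\[
H^1_{\boe}(\R^3):=\{\bn:\R^3\to\Sp \mid \bn-\boe\in H^1(\R^3;\R^3)\},
\]
and its energy is
\begin{equation}\label{energy}
\cE[\bn]=\int_{\R^3}\Big\{\frac12|\nabla\bn|^2+\sum_{j=1}^3(\bn-\boe)\cdot(\bd_j\times\rd_j\bn)+W(\bn)\Big\}dx+\mu\,\cI[\bn].
\end{equation}
The constant vectors $\bd_j\in\R^3$ describe the Dzyaloshinskii--Moriya (DM) interaction, and
\[
W(\bn)=h(1-\bn\cdot\boe)+\frac k2\big(1-(\bn\cdot\boe)^2\big)
\]
collects the Zeeman term and the anisotropy. The last term in \eqref{energy} is a long-range interaction of strength $\mu>0$. The two standard ones \cite{HubSch} are
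\begin{align*}
\cI_{\rm s}[\bn]&=\frac12\int_{\R^3}|\nabla u|^2dx,\qquad \Delta u=\Div\bn &&\text{(stray field)},\\
\cI_{\rm m}[\bn]&=\inf_{\nabla\mathbf u\in L^2}\int_{\R^3}\Big\{|\varepsilon(\mathbf u)-\bn\otimes\bn+\boe\otimes\boe|^2+\frac{\lambda_0}2(\Div\mathbf u)^2\Big\}dx&&\text{(magnetostriction)}.
\end{align*}
Here $\varepsilon(\mathbf u)$ is the symmetrized gradient of the displacement, and $\lambda_0>-2/3$ is the ratio of the Lam\'e constants. Both have the form
\begin{equation}\label{nonlocal}
\cI[\bn]=\int_{\R^3}\langle A(\xi)\hat g(\xi),\hat g(\xi)\rangle\,d\xi,\qquad g=G(\bn)-G(\boe),
\end{equation}
where the Fourier transform is unitary, $G:\Sp\to\R^d$ is smooth, and $A$ is a smooth, even, $0$-homogeneous function on $\R^3\setminus\{0\}$ with values in the real symmetric nonnegative matrices. We allow any interaction of this form.

Suppose that all $\bd_j$ vanish and $W\ge0$. Under the dilation $\bn(\cdot/s)$ the exchange energy is multiplied by $s$ and the other terms by $s^3$. Hence no nonconstant state is a local minimizer; this is Derrick's theorem \cite{Der64}. The DM term scales like $s^2$ and has no sign. Bogdanov and Yablonskii \cite{BogYab89} and Bogdanov \cite{Bog95} proposed that it can therefore stabilize localized states.

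In the plane this proposal is now well understood. Melcher \cite{Mel14} constructed minimizing skyrmions, and Li and Melcher \cite{LiMel18} proved the stability of equivariant ones in strong fields. The Bogomol'nyi case $h+k=0$ is analyzed in \cite{DorMel17,IMRS}. Ibrahim and Shimizu \cite{IbrShi} constructed equivariant skyrmions for all $h>|k|$ and studied their monotonicity and stability. Very recently, Duan \cite{Duan}, Di Fratta, Muratov, Simon and Slastikov \cite{DMSS}, and Li \cite{Li} proved in large parameter ranges that the equivariant skyrmion is the only minimizer of its degree, up to translation.

In three dimensions the evidence has been numerical and experimental. Hopfions have been computed within symmetric or finite-dimensional classes of trial states \cite{BorRyb,Met}, and by full simulations in conical backgrounds \cite{KucKis}. Finite pieces of a skyrmion string that end in two point singularities (Bloch points) are called \emph{torons} or \emph{dipole strings}. They have been computed in \cite{LeoIno,Mul,Kuc} and observed in a nanocylinder \cite{Sav}. To our knowledge, there has been no proof that an energy of the form \eqref{energy} has a stable localized state in $\R^3$. The purpose of this paper is to give one.

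\subsection{Main results}

Our starting point is the planar energy of \cite{IbrShi}. For $\bn\in H^1_{\boe_3}(\R^2)$ it reads
\begin{equation}\label{planar}
\begin{gathered}
U[\bn]=\int_{\R^2}\Big\{\frac12|\nabla\bn|^2+r(\bn-\boe_3)\cdot(\nabla\times\bn)+V(\bn)\Big\}dx,\\
V(\bn)=\frac12(1-n_3)^2+\frac{\beta^2}2(1-n_3)(3+n_3).
\end{gathered}
\end{equation}
Let $\bn_*$ be its equivariant skyrmion, and put $Z_*:=\int_{\R^2}(1-\bn_*\cdot\boe_3)dx>0$. Proposition \ref{Pcrit} below provides $\beta_0>0$ and, for each $\beta\in(0,\beta_0)$, a coupling $r=r_\beta$ at which $U[\bn_*]=0$. For such $\beta$ and any rotation $O\in SO(3)$ we take the material constants
\begin{equation}\label{material}
\boe=O\boe_3,\qquad \bd_1=r_\beta O\boe_1,\qquad \bd_2=r_\beta O\boe_2,\qquad \bd_3=0,\qquad k=\beta^2-1.
\end{equation}
Write $x=(x',t)\in\R^2\times\R$. When $\mu=0$ and $h=1+\beta^2$, the infinite string $O\bn_*(x')$ has zero energy per unit length. We measure the length of an arbitrary state by
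\[
\lambda[\bn]:=\frac1{Z_*}\int_{\R^3}(1-\bn\cdot\boe)\,dx=\frac1{2Z_*}\nor{\bn-\boe}{L^2}^2 .
\]
Away from the origin, the convolution kernel of the multiplier $A$ is a smooth function $K$, homogeneous of degree $-3$ \cite{Stein}. We set
\begin{equation}\label{kappa}
\kappa:=\langle K(\boe_3)M,M\rangle,\qquad M:=\int_{\R^2}\big(G(O\bn_*)-G(\boe)\big)dx'.
\end{equation}
The condition $\kappa>0$ will mean that the two ends of a string repel each other.

\begin{alpthm}[Existence]\label{TA}
Let $0<\beta<\beta_0$, assume \eqref{material}, and suppose that $\kappa>0$. There are $\alpha\in\R$ and $\gamma,\mu_0,C>0$ with the following property. Let
\begin{equation}\label{range}
0<\mu<\mu_0,\qquad |\log\mu|^{20}\le L\le\mu^{-1/5},\qquad h=1+\beta^2+\frac\mu{Z_*}\Big(\frac\kappa{L^2}-\alpha\Big).
\end{equation}
Then the set $\cM$ of minimizers of $\cE$ on
\[
\cA:=\{\bn\in H^1_\boe(\R^3)\mid L/2\le\lambda[\bn]\le2L\}
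\]
is nonempty, and each $\bn\in\cM$ has the following properties.
\begin{itemize}
\item (Local minimality) We have $|\lambda[\bn]-L|\le CL/|\log\mu|$, and
\[
\cE[\bn]\le\cE[\bn']\quad\text{for all }\bn'\in H^1_\boe(\R^3)\text{ with }\nor{\bn'-\bn}{L^2}\le C^{-1}\sqrt L .
\]
In particular, $\bn$ is a nonconstant weak solution of the static Landau--Lifshitz equation in $\R^3$. Its energy tends to $2\gamma$ as $\mu\to0$.
\item (Shape) Put $\ell=|\log\mu|^2$. After a translation of $\bn$, there is $T$ with $|T-L|\le CL/|\log\mu|$ such that
\[
\int_{\R^2\times(0,T)}|\bn-O\bn_*(x')|^2dx+\int_{\{t<-3\ell\}\cup\{t>T+3\ell\}}|\bn-\boe|^2dx\le C\mu^{4/5}.
\]
\item (Singular ends) The map $\bn$ is continuous on neither of the half-spaces $\{t<T/2\}$ and $\{t>T/2\}$.
\end{itemize}
\end{alpthm}

Thus, for each small $\mu$, solitons exist in an interval of applied fields. The constraint defining $\cA$ is inactive and produces no Lagrange multiplier. The second result shows that the solitons withstand perturbations of both the state and the material.

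\begin{alpthm}[Stability]\label{TB}
In the setting of Theorem \ref{TA} the following statements hold.
\begin{itemize}
\item (Energy barrier) If $\lambda[\bn]\in\{L/2,2L\}$, then $\cE[\bn]\ge\min_\cA\cE+\kappa\mu/(4L)$.
\item (Lyapunov stability) The set $\cM$ is compact in $H^1$ modulo translations. For every $\epsilon>0$ there is $\epsilon'>0$ such that every $L^2$-continuous path $[0,\infty)\ni s\mapsto\bn_s\in H^1_\boe(\R^3)$ with
\[
\dist_{H^1}(\bn_0,\cM)<\epsilon',\qquad \cE[\bn_s]\le\cE[\bn_0]\quad(s\ge0)
\]
satisfies $\dist_{H^1}(\bn_s,\cM)<\epsilon$ for all $s\ge0$.
\item (Persistence) Make sufficiently small changes in the exchange tensor, in $\bd_1,\bd_2,\bd_3$ and $\mu$, and in $W$ as an element of $C^2(\Sp)$. Replace $\boe$ by the minimum point of the new potential, and normalize its minimum to be zero. Then the new energy also has a nonempty set of nonconstant local minimizers that is compact modulo translations and Lyapunov stable.
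\end{itemize}
\end{alpthm}

The second statement applies in particular to weak solutions of the Landau--Lifshitz--Gilbert equation that obey the energy inequality. The hypothesis $\kappa>0$ can be checked explicitly.

\begin{alpcor}\label{CC}
Theorems \ref{TA} and \ref{TB} hold in each of the following cases.
\begin{enumerate}
\item[(i)] $\cI=\cI_{\rm s}$ and $|\boe\cdot\boe_3|<1/\sqrt3$.
\item[(ii)] $\boe=\pm\boe_3$ and $\cI=\cI_{\rm m}+a\,\cI_{\rm s}$, with $a\ge0$ sufficiently small.
\end{enumerate}
In particular, the energy made of exchange, DM interaction, anisotropy, Zeeman term and stray field has stable finite-energy solitons in $\R^3$ for a nonempty open set of parameters.
\end{alpcor}

\begin{remark}
Case (ii) contains the DM interactions of the uniaxial classes $C_{nv}$ and $D_{2d}$, and, by persistence, those of class $D_n$ with a weak axial constant. The tensors in case (i) require lower symmetry; a rotation $O$ about $\boe_2$ gives a monoclinic one.
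\end{remark}

\begin{remark}
The parameter set that we obtain is small: the long-range interaction is weak, the interval of fields is short, and $\bd_3$ is close to zero. We do not treat the isotropic DM interaction of cubic crystals, the case $\mu=0$, or smooth hopfions.
\end{remark}

\subsection{Difficulty and idea of the proof}

\subsubsection*{Absence of topological protection}
In the plane, the degree splits the energy space into components on which one can minimize. The space $H^1_\boe(\R^3)$ has no such splitting, since $\bn(\cdot/s)\to\boe$ in $H^1$ as $s\to0$. We look instead for an interior local minimum of the least energy as a function of the length $\lambda$.

For $\mu=0$ and $\bd_3=0$ this function is concave. Indeed, cutting a state along a horizontal plane and reflecting the two pieces gives two states whose lengths and energies average to the original ones. A well can therefore only come from terms that spoil this reflection argument. For a string of length $T$ we will find the energy
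\[
\text{const}+\mu\kappa\Big(\frac1T+\frac T{L^2}\Big),
\]
which is smallest at $T=L$. The depth of this well is of order $\mu/L$. It is far below the energy of the two ends, whose shape we do not know.

\subsubsection*{The energy of an end}
Let $\gamma$ be the least energy needed to terminate a string. We first need to know that a long state with energy close to $2\gamma$ contains only one string. A three-dimensional null Lagrangian shows that a change of the degree of the horizontal slices by $j$ costs at least $j\Phi$, for a constant $\Phi>0$. An explicit trial map bounds $\gamma$ from above. Near the Bogomol'nyi case the ratio of this upper bound to $\Phi$ is close to $\pi/2$. Since $\pi/2<2$, two strings cannot share an end cheaply enough (Lemma \ref{Lend}).

\subsubsection*{Surgery}
Every state of low energy can be replaced by a straight string with two small caps (Proposition \ref{Psurg}). The replacement lowers the local energy, up to an exponentially small error, and the gain controls the distance between the two states. We then change the length of the straight part and \emph{keep the same caps}. Their unknown energies cancel in the comparison, so we need neither uniqueness, symmetry nor regularity of the ends.

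\subsubsection*{Comparison with the related results}
The known existence theorems for three-dimensional static solitons with values in $\Sp$, such as that of Lin and Yang \cite{LinYan} for the Faddeev model, rely on a higher-order term and on minimization in a homotopy class. Neither is available for \eqref{energy}.

We use two planar inputs. The first is the monotone profile of \cite{IbrShi}, with its pointwise bound by a harmonic map. The second is the calibration identity of Proposition \ref{Pcal}. It is due to Duan \cite{Duan} for the Zeeman potential, to Di Fratta, Muratov, Simon and Slastikov \cite{DMSS} for easy-axis anisotropy, and to Li \cite{Li} for the potential in \eqref{planar}. We include a proof only for completeness. Li also proves coercivity near the translates of $\bn_*$, which is the local part of Lemma \ref{Lrig}.

Our lower bound for an end is modeled on the estimates for point defects of harmonic maps \cite{BCL,ABL}. The surgery uses the projection argument of Hardt, Kinderlehrer and Lin \cite{HKL}, and an energy decay argument of Saint-Venant type \cite{Tou}.

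\subsection{Notations and organization of the paper}

From here until Section \ref{Sex} we replace $\bn$ by $O^T\bn$ and $G$ by $G(O\,\cdot)$. Thus $\boe=\boe_3$, and $O$ enters only through $G$. We write $\bw=\bn-\boe_3$, and $\bn(t)=\bn(\cdot,t)$ for a horizontal slice. Statements about slices hold outside a null set of heights $t$, which we discard. The positive constants $c,C$ may depend on $\beta$, $G$ and $A$, but not on $\mu$, $L$ or $\ell$.

Section \ref{Splanar} collects the planar estimates. Section \ref{Sexist} constructs the minimizers, Section \ref{Sshape} completes the proof of Theorem \ref{TA}, and Section \ref{Sstab} proves Theorem \ref{TB}. Corollary \ref{CC} is proved in Section \ref{Sex}. Two auxiliary proofs are left to the Appendix.

\section{The planar skyrmion of zero energy}\label{Splanar}

\subsection{The calibration identity}

Let $0<r<1$ and $0<\beta\le1$. By \cite[Theorem A]{IbrShi}, the equation
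\begin{equation}\label{ODE}
f''+\frac{f'}\rho-\frac{\sin f\cos f}{\rho^2}+\frac{2r\sin^2f}\rho=\sin f(1-\cos f)+\beta^2\sin f(1+\cos f)
\end{equation}
has a finite-energy solution with $f(0)=\pi$ such that $f$ and $f'$ decay exponentially and, for $\rho>0$,
\begin{equation}\label{IS}
0<f<\theta_r:=2\arctan\frac{2r}\rho,\qquad p:=-f'>q:=\frac{\sin f}\rho .
\end{equation}
In polar coordinates $(\rho,\psi)$ put $\bn_*=(-\sin\psi\sin f,\cos\psi\sin f,\cos f)$. This is a smooth critical point of $U$ \cite[Appendix]{IbrShi}. By \eqref{IS} we have $p(0)=q(0)>0$, and $\bn_*$ is a diffeomorphism from $\R^2$ onto $\Sp\setminus\{\boe_3\}$.

For $\bn\ne\boe_3$ let $v=\bn_*^{-1}(\bn)$. We regard functions of $\rho$ as functions of $\bn$ through $\rho=|v|$, and define
\[
F_j(\bn):=\rd_j\bn_*(v)\quad(j=1,2),\qquad F_j(\boe_3):=0,\qquad b:=\frac{p^2+q^2-2V}{2pq}.
\]
For a pair $B=(B_1,B_2)$ of tangent vectors at $\bn$, write $\det B:=-\bn\cdot(B_1\times B_2)$. The degree of $\bn\in H^1_{\boe_3}(\R^2)$ is the integer $N[\bn]=\frac1{4\pi}\int\det\nabla\bn$; with this sign, $N[\bn_*]=1$. Smooth maps that equal $\boe_3$ near infinity are dense in $H^1_{\boe_3}(\R^2)$ (see \cite{Mel14}), so
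\begin{equation}\label{degree}
\int_{\R^2}\chi(\bn)\det\nabla\bn\,dx=N[\bn]\int_{\Sp}\chi\qquad\text{for all }\chi\in C(\Sp).
\end{equation}

\begin{prop}[\cite{Duan,DMSS,Li}]\label{Pcal}
The functions $F$ and $b$ extend continuously to $\Sp$, with $|F(\bn)|\le C|\bn-\boe_3|$ and $\max|b|<1$. For every $\bn\in H^1_{\boe_3}(\R^2)$,
\begin{equation}\label{cal}
U[\bn]=N[\bn]\,U[\bn_*]+\int_{\R^2}\Big\{\frac12|B|^2-b(\bn)\det B\Big\}dx,\qquad B:=\nabla\bn-F(\bn).
\end{equation}
\end{prop}

The proof is in Section \ref{Acal}. Where $\bn\neq\boe_3$ we shall also use the variable $y:=x'-v$, so that $\bn=\bn_*(x'-y)$. Writing $\nabla'$ for the gradient in $x'$, we have
\begin{equation}\label{yvar}
B=-d\bn_*(v)\nabla'y,\qquad \det B=pq\det\nabla'y,\qquad \det\nabla'\bn=pq\det\nabla'v .
\end{equation}
The differential $d\bn_*(v)$ maps $\nu=v/|v|$ and $\tau=\nu^\perp$ to orthogonal vectors of lengths $p$ and $q$.

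\subsection{The critical coupling}

The following two numbers will bound the energy of an end from below and from above:
\[
\Phi_*:=\pi\int_0^\infty\sqrt{1-b^2}\,pq\,\rho^2d\rho,\qquad
\Gamma_*:=\frac{\pi^2}2\int_0^\infty(p^2+|b|pq)\,\rho^2d\rho .
\]

\begin{prop}\label{Pcrit}
There is $\beta_0\in(0,1)$ such that for each $\beta\in(0,\beta_0)$ one can choose $r=r_\beta\in(\frac12,\frac34)$ with
\[
U[\bn_*]=0\qquad\text{and}\qquad\Gamma_*<2\Phi_* .
\]
\end{prop}

\begin{proof}
In this proof the constants do not depend on $\beta$. By \eqref{cal}, $U[\bn_*]$ is the minimum of $U$ in degree one. It is therefore a concave, and hence continuous, function of $r\in(0,1)$. Put $\sigma=(1-\cos f)/(2r)$. Since $\int_{\R^2}pq\,dx=4\pi$, completing squares gives
\begin{equation}\label{bogo}
U[\bn_*]=4\pi(1-2r^2)+\frac12\int_{\R^2}\Big\{r^2(p+q-2\sigma)^2+(1-r^2)(p-q)^2+\beta^2(1-\cos f)(3+\cos f)\Big\}dx.
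\end{equation}
The two squares vanish for the profile $\theta_r$. Testing with $\theta_r$ cut off at radius $R$, we get
\[
4\pi(1-2r^2)\le U[\bn_*]\le4\pi(1-2r^2)+O(R^{-2}+\beta^2\log R)
\]
uniformly for $r\in[\frac12,\frac34]$. So for small $\beta$ there is a zero $r_\beta$, and $r_\beta\to1/\sqrt2$ as $\beta\to0$.

Take $r=r_\beta$ and let $\beta\to0$. The integral in \eqref{bogo} tends to zero. Hence $p-\sigma$ and $q-\sigma$ tend to zero in $L^2(\R^2)$, and $\nor{\sigma}{L^2}^2\to4\pi$. By \eqref{IS} we have $0\le\sigma\le\bar\sigma:=4r/(\rho^2+4r^2)$, and $\nor{\bar\sigma}{L^2}^2=4\pi$. Consequently
\[
\nor{\bar\sigma-\sigma}{L^2}^2\le\nor{\bar\sigma}{L^2}^2-\nor\sigma{L^2}^2\to0 .
\]
Thus $p$, $q$ and $\sigma$ converge in $L^2(\R^2)$ to $p_0:=2\sqrt2/(\rho^2+2)$, and
\[
bpq=\tfrac12(p^2+q^2)-2r^2\sigma^2-\tfrac12\beta^2(1-\cos f)(3+\cos f)\to0\quad\text{in }L^1(\R^2).
\]

To pass to the weight $\rho^2d\rho$ we need a uniform tail bound. Since $f\le4/\rho$, equation \eqref{ODE} gives $(\rho p)'\le q+2\sin^2f\le C\rho^{-2}$. Moreover $\int_{\rho/2}^\rho p\le f(\rho/2)\le8/\rho$, so $p\le16\rho^{-2}$ at some point of $[\rho/2,\rho]$. Together these imply $q<p\le C\rho^{-2}$. Using $1-|b|\le\sqrt{1-b^2}\le1$, we conclude that
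\[
\Phi_*\to\pi\int_0^\infty p_0^2\rho^2d\rho,\qquad\Gamma_*\to\frac{\pi^2}2\int_0^\infty p_0^2\rho^2d\rho .
\]
Hence $\Gamma_*/\Phi_*\to\pi/2<2$.
\end{proof}

\emph{From now on we fix $\beta\in(0,\beta_0)$ and $r=r_\beta$.} Then \eqref{cal} gives, in every degree,
\begin{equation}\label{Upos}
U[\bn]\ge c\nor{\nabla\bn-F(\bn)}{L^2}^2 .
\end{equation}

\subsection{Slices of small energy}

We record two elementary facts. First, the DM density in \eqref{planar} is bounded by $C|\bw|^2|\nabla\bw|$, because $w_3=-|\bw|^2/2$. Also $V\ge\beta^2|\bw|^2/2$. Therefore
\begin{equation}\label{dens}
\text{the integrand of \eqref{planar} is at least }\ c(|\nabla\bw|^2+|\bw|^2)-C|\bw|^4 .
\end{equation}
Second, let $\bar\bn$ be $\boe_3$ or a translate of $\bn_*$, so that $U[\bar\bn]=0$. Its Euler--Lagrange equation is
\[
-\Delta\bar\bn+2r\nabla\times\bar\bn-\big(1+\beta^2+(\beta^2-1)\bar n_3\big)\boe_3=\Lambda\bar\bn,
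\]
where $\Lambda$ is bounded and tends to $-2\beta^2$ at infinity. If $|\bar\bn+\bphi|=1$, then $\bar\bn\cdot\bphi=-|\bphi|^2/2$. Since $U$ is a quadratic polynomial, we obtain the exact formula
\begin{equation}\label{expand}
U[\bar\bn+\bphi]=\int_{\R^2}\Big\{\frac12|\nabla\bphi|^2+2r\phi_3(\rd_1\phi_2-\rd_2\phi_1)+\frac{1-\beta^2}2\phi_3^2-\frac\Lambda2|\bphi|^2\Big\}dx\le C\nor\bphi{H^1}^2 .
\end{equation}

\begin{lem}[Rigidity]\label{Lrig}
There are $\delta,C>0$ such that every $\bn\in H^1_{\boe_3}(\R^2)$ with $U[\bn]\le\delta$ has $N[\bn]\ge0$. If moreover $N[\bn]\in\{0,1\}$, then
\[
\nor{\bn-\bar\bn}{H^1}^2\le C\,U[\bn],
\]
where $\bar\bn=\boe_3$ if $N[\bn]=0$, and $\bar\bn$ is a translate of $\bn_*$ if $N[\bn]=1$.
\end{lem}

\begin{proof}
\textit{Step 1.} By \eqref{dens} there is $\epsilon_0>0$ with $c\nor\bw{H^1}^2\le U[\bn]+C|\{|\bw|\ge\epsilon_0\}|$. Choose $0\le\chi\in C_c^\infty(\R^2)$ such that $\chi(v)=1$ whenever $|\bn_*(v)-\boe_3|\ge\epsilon_0$. Since $\det\nabla v=\det(I-\nabla y)\ge\frac12-C|\nabla y|^2$, formulas \eqref{degree} and \eqref{yvar} give
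\begin{equation}\label{count}
\chi(v)\det\nabla v\ge\tfrac12\chi(v)-C|B|^2,\qquad\int_{\R^2}\chi(v)\det\nabla v\,dx=N[\bn]\int_{\R^2}\chi .
\end{equation}
With \eqref{Upos} it follows that $c\nor\bw{H^1}^2\le N[\bn]+CU[\bn]$. This proves the first assertion and the case $N[\bn]=0$.

\textit{Step 2.} Let $N[\bn_j]=1$ and $U[\bn_j]\to0$. We show that a subsequence converges to $\bn_*$ in $H^1$ after translations. By Step 1, $\bw_j$ is bounded in $H^1$. By \eqref{Upos}, any sequence of translates of $\bn_j$ has a subsequence that converges strongly in $H^1_{\rm loc}$ to a solution of $\nabla\bn=F(\bn)$. Such a solution is Lipschitz, and $y$ is constant on each component of $\{\bn\ne\boe_3\}$. Since $\bn_*$ omits $\boe_3$, these components have no boundary. So the limit is $\boe_3$ or a translate of $\bn_*$.

If all such limits were $\boe_3$, the vanishing lemma of Lions \cite{Lions} would give $\bw_j\to0$ in $L^4$. Then $\bw_j\to0$ in $H^1$ by \eqref{dens}, which is incompatible with $N[\bn_j]=1$. We may thus assume that $\bn_j\to\bn_*$ in $H^1_{\rm loc}$. A second nonconstant limit along translations tending to infinity would give $\int\chi\ge2\int\chi$ by \eqref{count}. Hence $\bphi_j:=\bn_j-\bn_*$ tends to zero in $L^4$, again by the vanishing lemma.

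In \eqref{expand} with $\bar\bn=\bn_*$ we have $|\phi_3|\le\frac12|\bphi|^2+|\bn_*-\boe_3||\bphi|$. So for a fixed large $R$,
\begin{equation}\label{garding}
c\nor{\bphi_j}{H^1}^2\le U[\bn_j]+C\nor{\bphi_j}{L^4}^4+C\int_{|x|<R}|\bphi_j|^2dx .
\end{equation}
Therefore $\bphi_j\to0$ in $H^1$.

\textit{Step 3.} Suppose that the lemma fails in degree one. Then there is a sequence as in Step 2 with $\bphi_j\neq0$ and $U[\bn_j]=o(\nor{\bphi_j}{H^1}^2)$. Choosing the translations to minimize $\nor{\bphi_j}{L^2}$, we may assume that $\bphi_j$ is orthogonal in $L^2$ to $\rd_1\bn_*$ and $\rd_2\bn_*$. A subsequence of $\bphi_j/\nor{\bphi_j}{H^1}$ converges weakly to some $\bpsi$ with the same orthogonality, and $\bpsi\neq0$ by \eqref{garding}.

On bounded sets, $|F(\bn_j)-F(\bn_*)-dF(\bn_*)\bphi_j|\le C|\bphi_j|^2$, where $F$ is extended smoothly off the sphere. Thus $\bpsi\cdot\bn_*=0$, and \eqref{Upos} gives $\rd_i\bpsi=dF_i(\bn_*)\bpsi$ for $i=1,2$. A solution of this linear system is smooth and is determined by its value at the origin. Since $\rd_1\bn_*$ and $\rd_2\bn_*$ are solutions whose values span the tangent plane there, $\bpsi$ lies in their span. This is a contradiction.
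\end{proof}

\section{Existence: variational approach}\label{Sexist}

For a map on $\R^2\times J$, where $J\subset\R$, define
\begin{equation}\label{E0}
\begin{gathered}
E_0[\bn;J]:=\int_J\Big\{U[\bn(t)]+\frac12\nor{\rd_t\bn(t)}{L^2}^2\Big\}dt=\int_{\R^2\times J}\cQ(\bn)\,dx,\\
\cQ(\bn):=\frac12|B|^2-b\det B+\frac12|\rd_t\bn|^2,\qquad B=\nabla'\bn-F(\bn).
\end{gathered}
\end{equation}
We write $E_0[\bn]=E_0[\bn;\R]$. By Proposition \ref{Pcal},
\begin{equation}\label{Qbounds}
c(|B|^2+|\rd_t\bn|^2)\le\cQ(\bn)\le C(|\nabla\bw|^2+|\bw|^2),\qquad|\nabla\bw|^2\le C\big(\cQ(\bn)+|\bw|^2\big).
\end{equation}
For the field $h$ in \eqref{range}, the full energy is
\begin{equation}\label{split}
\cE=E_0+\mu\Pi,\qquad\Pi[\bn]:=\cI[\bn]+\Big(\frac\kappa{L^2}-\alpha\Big)\lambda[\bn].
\end{equation}
The constant $\alpha$ will be fixed in Lemma \ref{Lint}.

\subsection{The energy of an end}

Maps that are close in $H^1$ need not be uniformly close. To interpolate between them we use the following form of the projection argument of \cite{HKL}, proved in Section \ref{Aproj}. For $|a|<\frac12$, let $\pi_a(\bz)$ be the point where the ray from $a$ through $\bz$ meets $\Sp$. This map is the identity on $\Sp$, and it is bounded in $C^2$ on $\{\frac34\le|\bz|\le1\}$ uniformly in $a$.

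\begin{lem}\label{Lproj}
Let $\bar\bn$ be $\boe_3$ or a translate of $\bn_*(x')$. Let $\bz\in H^1_{\rm loc}(\R^3;\R^3)$ satisfy $|\bz|\le1$, and let $S\subset\R^3$ be measurable. There is $a$ such that $\pi_a(\bz)\in H^1_{\rm loc}(\R^3;\Sp)$ and
\[
\int_S|\nabla(\pi_a(\bz)-\bar\bn)|^2+|\pi_a(\bz)-\bar\bn|^2\,dx\le C\int_S|\nabla(\bz-\bar\bn)|^2+|\bz-\bar\bn|^2\,dx,
\]
where $C$ does not depend on $\bz$ or $S$.
\end{lem}

\begin{lem}[Closing a slice]\label{Lclose}
Let $\bom\in H^1_{\boe_3}(\R^2)$ satisfy $U[\bom]\le\delta$ and $N[\bom]\in\{0,1\}$, and let $\bar\bn$ be given by Lemma \ref{Lrig}. There is $\bn\in H^1_{\rm loc}(\R^3;\Sp)$, equal to $\bom$ for $t\le0$ and to $\bar\bn$ for $t\ge1$, such that
\[
E_0[\bn;(0,1)]+\nor{\bn-\bar\bn}{H^1(\R^2\times(0,1))}^2\le C_1U[\bom],
\]
where $C_1\ge1$ does not depend on $\bom$.
\end{lem}

\begin{proof}
Apply Lemma \ref{Lproj} to the linear interpolation between $\bom$ and $\bar\bn$, with $S=\R^2\times(0,1)$. Lemma \ref{Lrig} gives the $H^1$ bound, and \eqref{expand} then gives the bound on $E_0$.
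\end{proof}

Let $\gamma$ be the infimum of $E_0[\bn]$ over all maps with $\bw\in H^1$ on bounded slabs that equal $\boe_3$ for all sufficiently negative $t$ and a translate of $\bn_*$ for all sufficiently positive $t$. The orientation is immaterial, since $E_0$ is invariant under $t\mapsto-t$.

\begin{lem}[Key lemma]\label{Lend}
There is $\Phi$ with $0<\Phi\le\gamma<2\Phi$ such that
\begin{equation}\label{jump}
E_0[\bn;(t_1,t_2)]\ge\Phi\,\big|N[\bn(t_2)]-N[\bn(t_1)]\big|-C\big(U[\bn(t_1)]+U[\bn(t_2)]\big)
\end{equation}
whenever $t_1<t_2$ and $\bw\in H^1$ on bounded slabs.
\end{lem}

\begin{proof}
\textit{Step 1. Lower bound.} Since $\Gamma_*<2\Phi_*$, we can choose a smooth function $\varphi$ on $[0,\infty)$, constant near $0$ and zero near infinity, with
\[
0\le-\varphi'\le\sqrt{1-b^2}\,pq,\qquad\Phi:=\int_{\R^2}\varphi(|v|)dv=\pi\int_0^\infty|\varphi'|\rho^2d\rho>\frac{\Gamma_*}2 .
\]
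On $\R^3\times\Sp$ consider the smooth two-form
\begin{align*}
\omega&=\varphi(|v|)\,(dy_1\wedge dy_2-dv_1\wedge dv_2)\\
&=\varphi(|v|)\,(dx_1\wedge dx_2-dv_1\wedge dx_2-dx_1\wedge dv_2).
\end{align*}
Since $d\varphi=\varphi'\,\nu\cdot(dx'-dy)$ and $d\varphi\wedge dv_1\wedge dv_2=0$, we have
\[
d\omega=\varphi'(|v|)\,(\nu\cdot dx')\wedge dy_1\wedge dy_2 .
\]
Each term of $\omega$ contains at most one differential of the target variable. Its pullback by the graph of an $H^1$ map therefore commutes with $d$, even if the map has singularities. To see this, extend the coefficients from $\Sp$ to $\R^3$ and mollify the map. The pullbacks of $\omega$ and $d\omega$ are integrable on bounded slabs, because they vanish outside a set $\{|\bw|\ge c\}$ of finite measure. Hence Stokes' formula holds on $\R^2\times(t_1,t_2)$.

By \eqref{degree}, \eqref{yvar} and \eqref{Upos}, the integral of $\omega$ over a slice is
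\[
\int_{\R^2}\varphi\det\nabla'y\,dx'-\Phi N[\bn(t)]=-\Phi N[\bn(t)]+O(U[\bn(t)]).
\]
The density of $d\omega$ has modulus
\[
|\varphi'|\,|\det(\rd_\tau y,\rd_ty)|=\frac{|\varphi'|}{pq}|B\tau\times\rd_t\bn|\le\frac{1-b^2}2|B\tau|^2+\frac12|\rd_t\bn|^2\le\cQ(\bn).
\]
In the last step we used $|b\det B|\le\frac12|B\nu|^2+\frac12b^2|B\tau|^2$. This proves \eqref{jump}, and in particular $\gamma\ge\Phi$.

\textit{Step 2. Upper bound.} Let $\vartheta\in[0,\pi]$ be the angle between $x$ and $\boe_3$. Define
\[
\bn(x)=\bn_*(v(x)),\qquad v(x)=\frac{x'}{\sin^2(\vartheta/2)},
\]
and $\bn=\boe_3$ on the positive $t$-axis. Then $|v|=2|x|\cot(\vartheta/2)$ and $y=-|x|Y(\vartheta)x'/|x'|$, where $Y=\sin\vartheta\cot^2(\vartheta/2)$. Since $Y'=(\cos\vartheta-2)\cot^2(\vartheta/2)$,
\[
|\nabla y|^2=Y^2+Y'^2+\frac{Y^2}{\sin^2\vartheta}=(6-4\cos\vartheta)\cot^4\frac\vartheta2 .
\]
By \eqref{yvar} and $q\le p$ we have $\cQ(\bn)\le\frac12(p^2+|b|pq)|\nabla y|^2$. Using $\rho=|v|$ as the radial variable, we get
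\[
E_0[\bn]\le\frac\pi4\int_0^\pi(1+\cos\vartheta)(6-4\cos\vartheta)\,d\vartheta\int_0^\infty\frac{p^2+|b|pq}2\rho^2d\rho=\Gamma_*,
\]
because the first integral equals $4\pi$.

The map $\bn$ is smooth off a half-line, and $|v|\ge|x'|$. So $\bw\in H^1$ on bounded slabs, by \eqref{Qbounds}. For $t<0$ the map $v(\cdot,t)$ is a radial diffeomorphism of $\R^2$, and $N[\bn(t)]=1$. For $t>0$ it stays away from $0$, and $N[\bn(t)]=0$. Since $E_0[\bn]<\infty$, there are slices of both kinds with arbitrarily small $U$. Closing them by Lemma \ref{Lclose} gives $\gamma\le\Gamma_*<2\Phi$.
\end{proof}

We put $\eta:=(2\Phi-\gamma)/2>0$, so that $4\Phi=2\gamma+4\eta$.

\subsection{Reduction to straight strings}

\begin{prop}[Surgery]\label{Psurg}
Let $\ell$ be sufficiently large and $L\ge\ell^{10}$. Suppose that $\bn\in\cA$ and $E_0[\bn]\le2\gamma+\eta$. After a translation of $\bn$, there are $\hat\bn\in H^1_{\boe_3}(\R^3)$ and $T=\lambda[\bn]+O(\sqrt L)$ such that:
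\begin{enumerate}
\item[(i)] $\hat\bn=\boe_3$ outside the cylinder $\{|x'|\le\ell^4,\ -3\ell\le t\le T+3\ell\}$;
\item[(ii)] $\hat\bn(t)=\bom$ for $0\le t\le T$, where $\bom$ does not depend on $t$ and $\nor{\bom-\bn_*}{H^1}\le Ce^{-c\ell}$;
\item[(iii)] $E_0[\hat\bn]+cL^{-2}\nor{\hat\bn-\bn}{L^2}^2\le E_0[\bn]+CLe^{-c\ell}$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1. There is exactly one string.} Call a height $t$ \emph{good} if $U[\bn(t)]\le\delta$. We decrease $\delta$ once and for all so that the error terms in four applications of \eqref{jump} at good heights add up to less than $3\eta$. Then $N[\bn(t)]$ cannot have total variation $4$ or more along five or fewer increasing good heights, since this would give $E_0[\bn]>4\Phi-3\eta=2\gamma+\eta$.

Because $\bw\in H^1(\R^3)$, there are good heights of degree zero arbitrarily far in both directions. It follows that every good height has degree $0$ or $1$. It also follows that no good height of degree zero lies between two of degree one.

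The heights that are not good have measure at most $C$. Moreover
\begin{equation}\label{holder}
\nor{\bn(t)-\bn(t')}{L^2}^2\le2(t'-t)E_0[\bn;(t,t')]\qquad(t<t').
\end{equation}
With Lemma \ref{Lrig} this shows that $\nor{\bw(t)}{L^2}\le C$ for all $t$. Hence, if $t$ is good of degree zero or is not good,
\begin{equation}\label{outer}
\nor{\bw(t)}{L^2}^2\le CU[\bn(t)].
\end{equation}
These heights contribute $O(1)$ to $\lambda[\bn]$, so good heights of degree one exist. For them, $\nor{\bw(t)}{L^2}^2=2Z_*+O(U[\bn(t)]^{1/2})$. Let $t_-$ and $t_+$ be their infimum and supremum. Integrating in $t$ and using the Cauchy--Schwarz inequality, we find that $t_\pm$ are finite and
\[
t_+-t_-=\lambda[\bn]+O(\sqrt L).
\]

\textit{Step 2. Horizontal cuts.} For $0<s<\ell$ let
\[
H(s):=E_0\big[\bn;\{t\mid|t-t_-|>s,\ |t-t_+|>s\}\big],
\]
and let $\Sigma(s)$ be the sum of $U[\bn(t)]$ over the four heights $t_-\pm s$, $t_+\pm s$. Then $-H'\ge\Sigma$ almost everywhere. Put $c_1=1/(4C_1)$. We claim that for some $s$ the four heights are good and
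\begin{equation}\label{SV}
2C_1\Sigma(s)\le H(s)+e^{-c_1\ell}.
\end{equation}
Otherwise $\log(H+e^{-c_1\ell})$ would decrease by at least $(\ell-C)/(2C_1)$ on $(0,\ell)$. This is impossible for large $\ell$, since this function takes values in $[-c_1\ell,C]$.

Fix such an $s$, and abbreviate $H=H(s)$, $\Sigma=\Sigma(s)$. The slices at $t_--s$ and $t_++s$ have degree zero, and those at $t_-+s$ and $t_+-s$ have degree one. Translate $\bn$ so that $t_-+s=-1$ and Lemma \ref{Lrig} associates $\bn_*$ itself with this slice. Put $T=t_+-s-1$, and let $\bn_*(\cdot-a)$ be associated with the slice at $t_+-s$. Define
\[
\tilde\bn(x',t)=\begin{cases}
\bn(x',t),&|t-t_-|\le s,\\
\bn_*(x'),&0\le t\le T,\\
\bn(x'+a,t),&|t-t_+|\le s,\\
\boe_3,&t\le t_--s-1\ \text{ or }\ t\ge t_++s+1,
\end{cases}
\]
and fill the four remaining unit slabs by Lemma \ref{Lclose}. Then $\tilde\bn=\boe_3$ for $t\notin(-3\ell,T+3\ell)$. By \eqref{SV},
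\begin{equation}\label{gain1}
E_0[\tilde\bn]\le E_0[\bn]-H+C_1\Sigma\le E_0[\bn]-\tfrac12H+e^{-c_1\ell}.
\end{equation}

We next estimate $\tilde\bn-\bn$. Below $t_--s$ and above $t_++s$, both maps are within $C(H+\Sigma)^{1/2}$ of $\boe_3$ in $L^2$, by \eqref{outer} and Lemma \ref{Lclose}. For $-1\le t\le T+1$, estimate \eqref{holder} and Lemma \ref{Lrig} give
\[
\nor{\bn(t)-\bn_*}{L^2}^2\le CL(H+\Sigma).
\]
Taking $t=T+1$, we obtain
\[
\min\{1,|a|^2\}\le C\nor{\bn_*(\cdot-a)-\bn_*}{L^2}^2\le CL(H+\Sigma).
\]
The shift by $a$ contributes at most $C\min\{1,|a|^2\}\nor\bw{H^1}^2$ to $\nor{\tilde\bn-\bn}{L^2}^2$, and $\nor\bw{H^1}^2\le CL$ by \eqref{Qbounds}. Adding the contributions and using \eqref{SV}, we arrive at
\begin{equation}\label{dist1}
\nor{\tilde\bn-\bn}{L^2}^2\le CL^2(H+e^{-c_1\ell}).
\end{equation}

\textit{Step 3. A cylindrical cut.} Let $J=(-3\ell,0)\cup(T,T+3\ell)$ and $\tilde\bw=\tilde\bn-\boe_3$. The function $\tilde\bw$ vanishes at the outer endpoints of $J$. Poincar\'e's inequality in $t$ and \eqref{Qbounds} therefore give
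\begin{equation}\label{poincare}
\int_{D\times J}|\nabla\tilde\bw|^2+|\tilde\bw|^2\,dx\le C\ell^2\int_{D\times J}\cQ(\tilde\bn)\,dx
\end{equation}
for every measurable $D\subset\R^2$. For integers $j\in[\ell,\ell^4-1]$ put $H_j:=\int_{\{|x'|>j\}\times J}\cQ(\tilde\bn)dx$. Let $\chi_j(x')$ equal $1$ for $|x'|\le j$, vanish for $|x'|\ge j+1$, and be linear in $|x'|$ in between.

Let $\hat\bn$ be the projection of $\bz=\boe_3+\chi_j\tilde\bw$ given by Lemma \ref{Lproj}, with $\bar\bn=\boe_3$ and $S=\{j<|x'|<j+1\}\times J$. Property (i) is clear. Property (ii) follows from the exponential decay of $\bn_*-\boe_3$ and $\nabla\bn_*$, and from the smoothness of the projection near $\Sp$. In particular $U[\bom]\le Ce^{-c\ell}$. By \eqref{Qbounds} and \eqref{poincare},
\begin{align*}
E_0[\hat\bn]&\le E_0[\tilde\bn]-H_j+C_2\ell^2(H_j-H_{j+1})+CLe^{-c\ell},\\
\nor{\hat\bn-\tilde\bn}{L^2}^2&\le C\ell^2H_j+CLe^{-c\ell}.
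\end{align*}
We can choose $j$ with $2C_2\ell^2(H_j-H_{j+1})\le H_j+e^{-\ell}$. Otherwise $H_j+e^{-\ell}$ would shrink by the factor $1-(2C_2\ell^2)^{-1}$ at each of at least $\ell^4/2$ steps, and would end below $Ce^{-c\ell^2}<e^{-\ell}$. For this $j$,
\[
E_0[\hat\bn]+c\ell^{-2}\nor{\hat\bn-\tilde\bn}{L^2}^2\le E_0[\tilde\bn]+CLe^{-c\ell}.
\]
Together with \eqref{gain1} and \eqref{dist1}, this proves (iii).
\end{proof}

\subsection{The interaction between the ends}

Let $\hat\bn$ be as in Proposition \ref{Psurg}. Denote by $\bn^\sharp$ the map with the same two caps whose straight part has length $L$ instead of $T$. By (i) and (ii),
\begin{equation}\label{stretch}
\begin{gathered}
E_0[\hat\bn]-E_0[\bn^\sharp]=O(Le^{-c\ell}),\qquad\lambda[\hat\bn]-\lambda[\bn^\sharp]=T-L+O(Le^{-c\ell}),\\
\lambda[\bn^\sharp]=L+O(\ell^9+Le^{-c\ell}).
\end{gathered}
\end{equation}
In particular $\bn^\sharp\in\cA$.

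\begin{lem}\label{Lint}
There is $\alpha\in\R$, depending only on $\bn_*$, $G$ and $A$, such that
\[
\cI[\hat\bn]-\cI[\bn^\sharp]=\alpha(T-L)+\kappa\Big(\frac1T-\frac1L\Big)+O\big(\ell^9L^{-2}+Le^{-c\ell}\big).
\]
\end{lem}

\begin{proof}
Let $\langle\cdot,\cdot\rangle_A$ be the symmetric bilinear form in \eqref{nonlocal}. It is translation invariant and bounded on $L^2$, and it is given by the kernel $K$ on functions with separated supports. Put $g_*=G(\bn_*)-G(\boe_3)$ and
\[
\mathcal S(T):=\langle1_{(0,T)}g_*,1_{(0,T)}g_*\rangle_A,\qquad \mathcal K(t):=\iint\langle K(x'-y',t)g_*(y'),g_*(x')\rangle\,dx'dy',
\]
where indicator functions refer to $t$. For $T,s>0$, bilinearity and translation invariance give
\begin{align*}
\mathcal S(T+2s)-2\mathcal S(T+s)+\mathcal S(T)&=2\langle1_{(0,s)}g_*,1_{(T+s,T+2s)}g_*\rangle_A\\
&=2\int_0^s\!\!\int_{T+s}^{T+2s}\mathcal K(t'-t)\,dt'dt .
\end{align*}
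As $\mathcal S$ is continuous, it follows that $\mathcal S''=2\mathcal K$ on $(0,\infty)$. Now $|K(x',t)-K(0,t)|\le C|x'|t^{-4}$, and $g_*$ decays exponentially. Hence $\mathcal K(t)=\kappa t^{-3}+O(t^{-4})$. Integrating twice, we find constants $\alpha,\alpha'$ with
\begin{equation}\label{string}
\mathcal S(T)=\alpha T+\alpha'+\frac\kappa T+O(T^{-2}).
\end{equation}

Write
\[
G(\hat\bn)-G(\boe_3)=g_-+1_{(0,T)}\bar g+g_+(\cdot-T\boe_3),\qquad\bar g=G(\bom)-G(\boe_3),
\]
with $g_-$ supported in $\{-3\ell\le t\le0\}$ and $g_+$ in $\{0\le t\le3\ell\}$. The same formula holds for $\bn^\sharp$ with $L$ in place of $T$. By (i) and (ii),
\[
\nor{g_\pm}{L^1}\le C\ell^9,\qquad\nor{\bar g-g_*}{L^2(\R^2)}\le Ce^{-c\ell},\qquad\nor{\bar g}{L^1(\R^2)}\le C .
\]
We expand the quadratic form and compare $\hat\bn$ with $\bn^\sharp$. The self-energies of $g_-$ and $g_+$ cancel. The interaction between the two caps is $O(\ell^{18}L^{-3})=O(\ell^9L^{-2})$. The interaction of either cap with the straight part changes only through a piece of length $O(L)$ at distance at least $L/4$, so it changes by $O(\ell^9L^{-2})$. Finally, the self-energies of the straight parts are $\mathcal S(T)$ and $\mathcal S(L)$, up to $O(Le^{-c\ell})$. The claim follows from \eqref{string}.
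\end{proof}

\subsection{The energy well}

Assume \eqref{range} with this value of $\alpha$, and take $\ell=|\log\mu|^2$. Then $L\ge\ell^{10}$, and for small $\mu$,
\begin{equation}\label{errors}
\mu^2L^3+\mu\ell^9L^{-2}+Le^{-c\ell}\le\frac{C\mu}{\ell L}.
\end{equation}
On $\cA$ we have $\mu|\Pi|\le C\mu L\le C\mu^{4/5}$. In particular $m:=\inf_\cA\cE$ is finite.

\begin{prop}\label{Pwell}
We have $m\to2\gamma$ as $\mu\to0$, uniformly in $L$. If $\mu$ is small and $\bn\in\cA$ satisfies $\cE[\bn]\le m+\eta/2$, then Proposition \ref{Psurg} applies to $\bn$, and
\begin{equation}\label{well}
\cE[\bn]\ge m+\mu\kappa\frac{(T-L)^2}{TL^2}+cL^{-2}\nor{\bn-\hat\bn}{L^2}^2-\frac{C\mu}{\ell L}.
\end{equation}
In particular, if $\cE[\bn]\le m+\mu/(\ell L)$, then
\begin{equation}\label{trap}
|T-L|+|\lambda[\bn]-L|\le\frac{CL}{\sqrt\ell},\qquad\nor{\bn-\hat\bn}{L^2}^2\le\mu^{4/5}.
\end{equation}
\end{prop}

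\begin{proof}
Take any competitor in the definition of $\gamma$, and join it to its mirror image by a piece of the string $\bn_*$. For small $\mu$ the length of this piece can be chosen so that $\lambda=L$. Hence $\limsup_{\mu\to0}m\le2\gamma$. For small $\mu$, the inequality $\cE[\bn]\le m+\eta/2$ therefore implies $E_0[\bn]\le2\gamma+\eta$.

Both $\bn$ and $\hat\bn$ are at $L^2$ distance $O(\sqrt L)$ from $\boe_3$, so
\[
\mu|\Pi[\bn]-\Pi[\hat\bn]|\le C\mu\sqrt L\nor{\bn-\hat\bn}{L^2}.
\]
By Young's inequality and Proposition \ref{Psurg} (iii),
\[
\cE[\bn]\ge\cE[\hat\bn]+cL^{-2}\nor{\bn-\hat\bn}{L^2}^2-C\mu^2L^3-CLe^{-c\ell}.
\]
By \eqref{split}, \eqref{stretch} and Lemma \ref{Lint},
\[
\cE[\hat\bn]-\cE[\bn^\sharp]=\mu\kappa\Big(\frac1T-\frac1L+\frac{T-L}{L^2}\Big)+O\big(\mu\ell^9L^{-2}+Le^{-c\ell}\big).
\]
The expression in large parentheses equals $(T-L)^2/(TL^2)$. Since $\cE[\bn^\sharp]\ge m$, estimate \eqref{well} follows from \eqref{errors}. It implies \eqref{trap}, because $\kappa>0$ and $T=\lambda[\bn]+O(\sqrt L)$.

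Finally, each half of $\hat\bn$ can be closed at the slice $\bom$ at a cost $O(e^{-c\ell})$. Thus $E_0[\hat\bn]\ge2\gamma-Ce^{-c\ell}$, and $\liminf_{\mu\to0}m\ge2\gamma$.
\end{proof}

\subsection{Direct method}

We treat $\cE$ and its perturbations together. Fix $\mu$ and $L$, and perturb the material as in Theorem \ref{TB}. The potential $W$ has a unique minimum point, which is nondegenerate. The same is then true of the new potential, whose minimum point is $R\boe_3$ for a rotation $R$ close to the identity. Let $\cE'[\bn]$ be the new energy of $R\bn$, for $\bn\in H^1_{\boe_3}(\R^3)$, and let $e'(\bn)$ be its local density.

The density $e'(\bn)$ differs from that of $\cE$ by at most $\epsilon(|\nabla\bw|^2+|\bw|^2)$. The nonlocal terms differ by at most $\epsilon\nor\bw{L^2}^2$. Here $\epsilon$ tends to zero with the size of the perturbation, and the case $\cE'=\cE$ is included. By \eqref{dens} and $|\bw|\le2$, for small $\mu$ and $\epsilon$ we have
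\begin{equation}\label{dens3}
e'(\bn)\ge c(|\nabla\bw|^2+|\bw|^2)-C|\bw|^{10/3}.
\end{equation}
Thus the sets $\{\bn\in\cA\mid\cE'[\bn]\le m+1\}$ are bounded in $H^1$, uniformly in the perturbation. Put $m':=\inf_\cA\cE'$. If $\epsilon$ is small enough in terms of $\mu$ and $L$, it follows that
\begin{equation}\label{transfer}
\bn\in\cA,\quad\cE'[\bn]\le m'+\frac\mu{4\ell L}\qquad\Longrightarrow\qquad\cE[\bn]\le m+\frac\mu{\ell L}.
\end{equation}

\begin{prop}\label{Pcomp}
Every minimizing sequence for $\cE'$ on $\cA$ has a subsequence that, after translations, converges strongly in $H^1$ to a minimizer. Every minimizer satisfies \eqref{trap}.
\end{prop}

\begin{proof}
Let $\bn_j$ be a minimizing sequence. By \eqref{transfer} we may assume that each $\bn_j$ satisfies \eqref{trap}. After translations there is then a fixed cube $\Omega_0$ with $\nor{\bw_j}{L^2(\R^3\setminus\Omega_0)}^2\le\mu^{4/5}$ for all $j$. Along a subsequence, $\bw_j$ converges to some $\bw=\bn-\boe_3$ weakly in $H^1$, strongly in $L^2_{\rm loc}$ and almost everywhere. At most $\mu^{4/5}/(2Z_*)$ of the length is lost in the limit, so $\bn\in\cA$ by \eqref{trap}.

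Let $\Omega\supset\Omega_0$ be a cube whose complement is tiled by unit cubes. On each unit cube,
\[
\nor{\bw_j}{L^{10/3}}^{10/3}\le C\nor{\bw_j}{L^2}^{4/3}\nor{\bw_j}{H^1}^2 .
\]
Since $\mu$ is small, \eqref{dens3} gives
\[
\int_{\R^3\setminus\Omega}e'(\bn_j)\,dx\ge c\nor{\bw_j}{H^1(\R^3\setminus\Omega)}^2 .
\]
On $\Omega$ the DM term and the potential converge, and the exchange term is a positive definite quadratic form in the gradient. The nonlocal term is a nonnegative quadratic form in a sequence that converges weakly in $L^2$, so it is lower semicontinuous. Therefore
\[
m'\ge\cE'[\bn]-\int_{\R^3\setminus\Omega}e'(\bn)\,dx+c\limsup_{j\to\infty}\Big(\nor{\bn_j-\bn}{H^1(\Omega)}^2+\nor{\bw_j}{H^1(\R^3\setminus\Omega)}^2\Big).
\]
Let $\Omega$ increase to $\R^3$. Since $\cE'[\bn]\ge m'$, we conclude that $\cE'[\bn]=m'$ and $\bn_j\to\bn$ in $H^1$. The last assertion follows from \eqref{transfer} and Proposition \ref{Pwell}.
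\end{proof}

\section{Shape analysis}\label{Sshape}

\begin{proof}[Proof of Theorem \ref{TA}]
By Proposition \ref{Pcomp} with $\cE'=\cE$, the set $\cM$ is nonempty and each $\bn\in\cM$ satisfies \eqref{trap}. Since $\sqrt{\lambda[\bn]}$ is a constant multiple of $\nor{\bn-\boe_3}{L^2}$, the set $\cA$ contains all states within $L^2$ distance $c\sqrt L$ of $\bn$. This is the local minimality. The energy tends to $2\gamma$ by Proposition \ref{Pwell}. The shape estimate follows from \eqref{trap} and Proposition \ref{Psurg} (i), (ii).

Suppose that $\bn$ is continuous on $\{t>T/2\}$. There it can be approximated locally in $H^1$ by smooth $\Sp$-valued maps, by mollifying and projecting. Hence the pullback by $\bn$ of the area form of $\Sp$ is closed in this half-space. It is also integrable, so its integral $-4\pi N[\bn(t)]$ over horizontal planes is the same for almost all $t>T/2$. But Step 1 of the proof of Proposition \ref{Psurg} shows that each of the degrees $0$ and $1$ occurs on a subset of $(T/2,\infty)$ of positive measure. This is a contradiction. The same argument applies on $\{t<T/2\}$.
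\end{proof}

\section{Stability}\label{Sstab}

\begin{proof}[Proof of Theorem \ref{TB}]
\textit{Energy barrier.} Let $\lambda[\bn]\in\{L/2,2L\}$. We may assume that $\cE[\bn]\le m+\eta/2$. Since $T=\lambda[\bn]+O(\sqrt L)$, we have $(T-L)^2/(TL^2)=(\frac12+o(1))/L$ as $\mu\to0$. Estimate \eqref{well} then gives $\cE[\bn]\ge m+\kappa\mu/(4L)$.

\textit{Lyapunov stability and persistence.} Let $\cE'$ be $\cE$ or a small perturbation of it, and let $\cM'$ be its set of minimizers on $\cA$. By Proposition \ref{Pcomp}, this set is nonempty and compact modulo translations. By \eqref{trap}, it consists of nonconstant local minimizers.

Given $\epsilon>0$, Proposition \ref{Pcomp} also provides $\zeta\in(0,\mu/(4\ell L))$ such that
\[
\bn\in\cA,\quad\cE'[\bn]\le m'+\zeta\qquad\Longrightarrow\qquad\dist_{H^1}(\bn,\cM')<\epsilon .
\]
The energy is uniformly continuous on bounded subsets of $H^1$. So if $\bn_0$ is close enough to $\cM'$, then $\bn_0\in\cA$ and $\cE'[\bn_s]\le\cE'[\bn_0]\le m'+\zeta$ for all $s$. Whenever $\bn_s\in\cA$, statements \eqref{transfer} and \eqref{trap} give $|\lambda[\bn_s]-L|\le L/4$. As $s\mapsto\lambda[\bn_s]$ is continuous, the path never leaves $\cA$. Hence it stays within distance $\epsilon$ of $\cM'$.
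\end{proof}

\section{Stray field and magnetostriction}\label{Sex}

\begin{proof}[Proof of Corollary \ref{CC}]
We return to the original spin coordinates and compute \eqref{kappa}. Away from the origin, the multipliers $\xi_i\xi_j/|\xi|^2$ and $\xi_3^4/|\xi|^4$ have the kernels
\begin{equation}\label{kernels}
-\rd_i\rd_j\frac1{4\pi|x|}=\frac{\delta_{ij}|x|^2-3x_ix_j}{4\pi|x|^5}\qquad\text{and}\qquad-\rd_3^4\frac{|x|}{8\pi}.
\end{equation}
The second one vanishes at $x=\boe_3$.

For the stray field, $G(\bn)=\bn$ and $A(\xi)=\xi\otimes\xi/(2|\xi|^2)$. The equivariance of $\bn_*$ gives $M=-Z_*\boe$. Hence
\[
\kappa_{\rm s}=\frac{Z_*^2}{8\pi}\big(1-3(\boe\cdot\boe_3)^2\big),
\]
which is positive in case (i).

For magnetostriction, $g=\bn\otimes\bn-\boe\otimes\boe$ takes values in the traceless symmetric matrices. At frequency $\xi$ put $\omega=\xi/|\xi|$ and $P=I-\omega\otimes\omega$. The strain ranges over the symmetric matrices $X$ with $PXP=0$. Minimizing $|X-M|^2+\frac{\lambda_0}2|\tr X|^2$ over these gives, with $\lambda_1=\lambda_0/(\lambda_0+2)>-\frac12$,
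\[
\langle A(\xi)M,M\rangle=|PMP|^2+\lambda_1(\omega\cdot M\omega)^2=|M|^2-2|M\omega|^2+(1+\lambda_1)(\omega\cdot M\omega)^2 .
\]
If $\boe=\pm\boe_3$, then $M=M_0\operatorname{diag}(1,1,-2)$ with $M_0=\frac12\int_{\R^2}\sin^2f\,dx>0$. Consequently
\[
\langle A(\xi)M,M\rangle=M_0^2\big\{5+\lambda_1-6(2+\lambda_1)\omega_3^2+9(1+\lambda_1)\omega_3^4\big\}.
\]
By \eqref{kernels},
\[
\kappa_{\rm m}=\frac{3(2+\lambda_1)}\pi M_0^2>0 .
\]
For $\cI_{\rm m}+a\,\cI_{\rm s}$ we get $\kappa=\kappa_{\rm m}-aZ_*^2/(4\pi)$, which is positive for small $a$. This is case (ii). The statement about open sets follows from case (i) and the persistence in Theorem \ref{TB}.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{Pcal}}\label{Acal}

The argument is that of \cite{Duan,DMSS,Li}, written in our normalization. Put $\sn=\sin f$, $\cs=\cos f$ and $P=\sqrt{2V}$. A subscript $\theta$ denotes the derivative with respect to the polar angle of the target, so that $V_\theta=\sn(1-\cs)+\beta^2\sn(1+\cs)$. Equation \eqref{ODE} gives
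\begin{equation}\label{pq}
\begin{gathered}
p'=-\frac{p+\cs q}\rho+2r\sn q-V_\theta,\qquad q'=-\frac{q+\cs p}\rho,\\
(bpq)'=-\frac{p^2+q^2+2\cs pq}\rho+2r\sn pq .
\end{gathered}
\end{equation}

\textit{Step 1. Behavior at infinity.} The positive decaying function $u=\sqrt\rho f$ satisfies $u''=(2\beta^2+o(1))u$. Thus $\zeta=-u'/u$ is eventually positive and solves $\zeta'=\zeta^2-2\beta^2+o(1)$. Since it neither blows up nor changes sign, it tends to $\sqrt2\beta$. Hence $p/f\to\sqrt2\beta$, which gives the continuity of $F$ and the bound on it. By \eqref{pq} and l'H\^opital's rule, $bpq\sim\beta f^2/(\sqrt2\rho)$, while $pq\sim\sqrt2\beta f^2/\rho$. So $b\to\frac12$, and $b$ is continuous on $\Sp$.

\textit{Step 2. The bound $|b|<1$.} We have
\[
2pq(1+b)=(p+q)^2-P^2,\qquad2pq(1-b)=P^2-(p-q)^2 .
\]
As $p\ge q$, it suffices to show that $J_+:=p+q-P>0$ and $J_-:=p-q-P<0$ on $[0,\infty)$. Both hold for large $\rho$ by Step 1. By \eqref{pq},
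\[
J_\pm'=\Big(P_\theta-\frac{1\pm\cs}\rho\Big)J_\pm+\frac{S_\pm}\rho,\qquad S_\pm:=2r\sn^2-(1\pm\cs)P\mp\sn P_\theta .
\]
Since $(1+\cs)P+\sn V_\theta/P\ge2\sqrt{(1+\cs)\sn V_\theta}\ge2\sn^2$, we have $S_+<0$. So $J_+$ times a positive integrating factor is decreasing. This factor is regular at $\rho=0$, where $1+\cs=O(\rho^2)$. Therefore $J_+>0$ on $[0,\infty)$.

Next, the function
\[
\frac{PS_-}{(1-\cs)\sn^2}=2r\sqrt{1+\beta^2\frac{3+\cs}{1-\cs}}-\frac{1-\cs+\beta^2(3+\cs)}{1+\cs}+1+\beta^2\frac{1+\cs}{1-\cs}
\]
is increasing in $\cs$, hence in $\rho$. So $J_-$ times a positive integrating factor first decreases and then increases. It is negative for large $\rho$, and also for small $\rho$ because $J_-(0)=-P<0$. Hence $J_-<0$ everywhere.

\textit{Step 3. The identity.} Where $\bn\ne\pm\boe_3$, write $\bn=(\sin\theta\,\tau,\cos\theta)$ with $\nu=(\cos\phi,\sin\phi)$ and $\tau=\nu^\perp$. We now evaluate $p,q,b,\sn,\cs$ at $\rho=f^{-1}(\theta)$. In orthonormal frames, $\nabla\bn$ and $B$ are represented by
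\[
D=\begin{pmatrix}-\rd_\nu\theta&-\rd_\tau\theta\\ \sn\,\rd_\nu\phi&\sn\,\rd_\tau\phi\end{pmatrix}\qquad\text{and}\qquad D-\begin{pmatrix}p&0\\0&q\end{pmatrix},
\]
and $\det D=\det\nabla\bn$. The integrand of \eqref{planar} is $\frac12|D|^2-r(1-\cs)\tr D+V$. Subtracting $\frac12|B|^2-b\det B$ and using the definition of $b$ leaves
\begin{equation}\label{rest}
b\det D+\big(p-bq-r(1-\cs)\big)D_{11}+\big(q-bp-r(1-\cs)\big)D_{22}.
\end{equation}
Put $X:=\sn(q-bp-r(1-\cs))=\rho q^2-\rho\,bpq-r\sn(1-\cs)$. From \eqref{pq} we find $X'=p(p-bq-r(1-\cs))$. Hence the last two terms of \eqref{rest} equal
\[
-X_\theta D_{11}+\frac X\sn D_{22}=\Div(X\nu).
\]
Both $X_\theta$ and $X/\sn$ are bounded, and they are $O(\theta)$ near $\theta=0$. So $X\nu$ is a Lipschitz function of $\bn$, it belongs to $W^{1,1}(\R^2)$, and its divergence integrates to zero.

On the set $\{\bn=\pm\boe_3\}$ the gradients of $\bn$ and $X\nu$ vanish almost everywhere, and the same pointwise identity holds by the definition of $b$. By \eqref{degree}, the integral of \eqref{rest} is thus $N[\bn]\int_{\Sp}b$. Taking $\bn=\bn_*$ shows that $\int_{\Sp}b=U[\bn_*]$. This proves \eqref{cal}. \qed

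\subsection{Proof of Lemma \ref{Lproj}}\label{Aproj}

We have $|d\pi_a(\bz)|\le C/|\bz-a|$, and $\int_{|a|<1/2}|\bz-a|^{-2}da\le C$ for every $\bz\in\R^3$. By Fubini's theorem, for almost every $a$ the set $\{\bz=a\}$ is null and $|\nabla\bz|/|\bz-a|\in L^2_{\rm loc}$. For such $a$, approximate $\pi_a$ by the Lipschitz maps $\min\{1,|\cdot-a|/\epsilon\}\,\pi_a$. This shows that $\pi_a(\bz)\in H^1_{\rm loc}$ and $|\nabla\pi_a(\bz)|\le C|\nabla\bz|/|\bz-a|$.

Put $\bphi=\bz-\bar\bn$. Where $|\bphi|\le\frac14$, we use $\pi_a(\bar\bn)=\bar\bn$, the uniform $C^2$ bound on $\pi_a$ and the boundedness of $\nabla\bar\bn$. They give
\[
|\nabla(\pi_a(\bz)-\bar\bn)|+|\pi_a(\bz)-\bar\bn|\le C(|\nabla\bphi|+|\bphi|).
\]
Where $|\bphi|>\frac14$, the average over $a$ of the square of the left side is at most
\[
C(|\nabla\bz|^2+1)\le C(|\nabla\bphi|^2+|\bphi|^2).
\]
Integrate over $S$, and choose an admissible $a$ for which the integral does not exceed its average. \qed

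\end{document}
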